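\documentclass{amsart}
\usepackage{amssymb,hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Einstein four-manifolds of Zoll type and the Jacobi spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed Einstein four-manifold whose geodesics are all closed, with the same length, is homothetic to the round $S^4$, the round $\mathbb{RP}^4$, or $\mathbb{CP}^2$ with the Fubini--Study metric. Nothing is assumed about the sectional curvature or the sign of the Einstein constant. The spectrum of the Jacobi operator along one geodesic gives a lower bound for the volume, which we compare with the upper bound of Gursky and LeBrun.
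\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A closed connected Riemannian manifold is called \emph{Zoll} if all its unit-speed geodesics are periodic with the same least period. The geodesics may intersect themselves. We classify the Einstein manifolds of this kind in dimension four.

\begin{theorem}\label{Main}
Let $(M,g)$ be a four-dimensional Zoll manifold. If $g$ is Einstein, then $(M,g)$ is homothetic to the round $S^4$, to the round $\mathbb{RP}^4$, or to $\mathbb{CP}^2$ with the Fubini--Study metric.
\end{theorem}

On the sphere a much weaker dynamical hypothesis is enough.

\begin{corollary}\label{Cor}
Let $g$ be an Einstein metric on $S^4$ which is not round. Then the unit vectors tangent to closed geodesics form a set of measure zero. Consequently, the number of eigenvalues of $\sqrt{-\Delta_g}$ not exceeding $\Lambda$ is
\begin{equation}\label{weyl}
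\frac{\Vol(S^4,g)}{32\pi^2}\,\Lambda^4+o(\Lambda^3).
\end{equation}
\end{corollary}

On the round sphere the multiplicities have order $\Lambda^3$, so \eqref{weyl} fails there.

Theorem \ref{Main} settles the common case of two old questions. The first asks which metrics are Zoll. Every sphere carries infinite-dimensional families of such metrics, and their curvature can change sign \cite[Chapter 4]{Besse}. On $\mathbb{CP}^2$ the Fubini--Study metric is expected to be the only one, and it is infinitesimally rigid \cite{Ts}. On $S^4$, roundness is known under the stronger Blaschke condition that the injectivity radius equals the diameter \cite[Appendix D]{Besse}. The case of $\mathbb{RP}^4$ is known without the Einstein condition \cite{LinS}.

The second question asks whether $S^4$ and $\mathbb{CP}^2$ carry Einstein metrics other than the standard ones. Gursky and LeBrun \cite{GL} excluded these on $\mathbb{CP}^2$ when the sectional curvature is nonnegative. Cheng \cite{Cheng} and Gursky--Malchiodi \cite{GM2} excluded them on $S^4$ when it is positive. The preprints \cite{OA1,OA2} classify all positive Einstein four-manifolds of nonnegative sectional curvature, and Li and Sun \cite{LS} prove uniqueness among toric metrics. These results need a curvature bound or a symmetry, and the Zoll condition supplies neither. To our knowledge Theorem \ref{Main} is new for both $S^4$ and $\mathbb{CP}^2$.

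From \cite{GM2} we take the idea of playing a comparison estimate against a gap theorem. There, a quadratic inequality is summed over the eigenvalues of the Hessian of the distance, and the Einstein equation removes the remaining curvature term. The resulting barrier puts the ADM mass on the wrong side of the gap found in \cite{GM1}. We too sum a quadratic inequality over eigenvalues and let the Einstein equation remove a linear term. We end at the volume gap of \cite{Gu,GL}, on which the mass gap rests.

Since we have no pointwise curvature bound, we use an $L^2$ bound along one geodesic, obtained from the Gauss--Bonnet formula, and a comparison for the spectrum of the Jacobi operator. Suppose that $M$ is simply connected, and scale $g$ so that
\begin{equation}\label{normal}
\text{the geodesics have least period }2\pi,\qquad \Ric=3\lambda g .
\end{equation}
Myers' theorem bounds $\lambda$ from above, but we need a bound from below. We show that $b_2(M)\le1$ and that
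\begin{equation}\label{lower}
\lambda\ge\frac{23}{36}>\frac1{\sqrt3}\quad\text{if }b_2=0,
\qquad
\lambda\ge\frac{7}{24}>\frac1{\sqrt{12}}\quad\text{if }b_2=1 .
\end{equation}
The numbers $1/\sqrt3$ and $1/\sqrt{12}$ are the largest values that the gap theorem allows for a nonstandard metric.

\subsection{Attribution and scope}
Lemmas \ref{lem:index} and \ref{lem:volume} are classical in substance. The first is a form of the Bott--Samelson theorem \cite[Chapter 7]{Besse}, and the second goes back to Weinstein \cite{We}, Yang \cite{Ya} and Reznikov \cite{Re}. We include short proofs of the statements we use. Averaging the Jacobi equation over the unit tangent bundle is an idea of Green and Berger; see \cite{Green}. Claim \ref{cl:trace} is a Peierls--Jensen inequality, and we use it in the spirit of the positive-density Lieb--Thirring estimates of \cite{FLLS}.

Berger conjectured that a simply connected manifold with all geodesics closed is automatically Zoll. This is known for $S^4$ \cite{RW}. We do not prove it for $\mathbb{CP}^2$, and this is why Corollary \ref{Cor} is stated only for the sphere.

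\section{Index and curvature estimates}\label{sec:index}

In this section and the next, $(M^4,g)$ is a simply connected Einstein Zoll manifold normalized by \eqref{normal}. We fix an orientation and write $SM$ for the unit tangent bundle. For $v\in SM$, the Einstein condition gives
\begin{equation}\label{w}
R(\cdot,v)v=\lambda I+w_v\ \text{ on }v^\perp,\qquad \tr w_v=0 .
\end{equation}
Along a geodesic $\gamma:\mathbb R/2\pi\mathbb Z\to M$ put $w=w_{\gamma'}$, and consider the operator
\[
H=-\nabla_t^2-w
\]
on periodic sections of the normal bundle. Let $e_1\le e_2\le\cdots$ be its eigenvalues. A normal field $J$ is a Jacobi field exactly when $HJ=\lambda J$. We also set
\[
\sigma^2(\gamma)=\frac1{2\pi}\int_0^{2\pi}\tr w^2\,dt .
\]

\begin{lemma}\label{lem:index}
We have $b_2(M)\le1$. Along every geodesic,
\begin{equation}\label{count}
e_9\le\lambda\quad\text{if }b_2=0,\qquad e_7\le\lambda\quad\text{if }b_2=1 .
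\end{equation}
\end{lemma}

\begin{proof}
The geodesic flow at time $2\pi$ is the identity, so every normal Jacobi field is periodic. Hence $\lambda$ is an eigenvalue of $H$ of multiplicity six. Let $k$ be the number of eigenvalues below $\lambda$. This is the Morse index of $\gamma$ in the free loop space $\mathcal LM$. It does not depend on $\gamma$, because $SM$ is connected and the multiplicity of $\lambda$ is constant. To prove \eqref{count} we need $k\ge3$ in the first case and $k\ge1$ in the second.

Subtracting a Jacobi field from a periodic field does not change the value of the index form. In this way any periodic field can be made to vanish at $t=0$. So $k$ is also the index of $\gamma|_{[0,2\pi]}$ with fixed endpoints. Since $t=2\pi$ is a conjugate point of multiplicity three, the Morse index theorem shows that every proper iterate of $\gamma$ has index at least $k+3$.

The critical set of the energy on $\mathcal LM$ consists of the constant loops and one copy of $SM$ for each length $2\pi j$, $j\ge1$. These critical manifolds are nondegenerate, again because all normal Jacobi fields are periodic. The copy with $j=1$ has index $k$, and the others have index at least $k+3$. Morse--Bott theory therefore gives
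\begin{equation}\label{morse}
H_j(\mathcal LM,M;\mathbb Z_2)=0\ \ (j<k),\qquad H_k(\mathcal LM,M;\mathbb Z_2)=\mathbb Z_2 .
\end{equation}

On the other hand, $\mathcal LM$ is connected and $\pi_j(\mathcal LM)=\pi_j(M)\oplus\pi_{j+1}(M)$. If $b_2=0$, then $M$ is $3$-connected. The pair $(\mathcal LM,M)$ is then $2$-connected, and \eqref{morse} gives $k\ge3$. If $b_2>0$, then $H_0(\mathcal LM,M;\mathbb Z_2)=0$ and
\[
H_1(\mathcal LM,M;\mathbb Z_2)=\pi_2(M)\otimes\mathbb Z_2=\mathbb Z_2^{\,b_2}.
\]
Now \eqref{morse} gives $k=1$ and $b_2=1$.
\end{proof}

The geodesic flow is a free circle action on $SM$. Let $Z$ be the quotient, a closed six-manifold, and let $x\in H^2(Z;\mathbb Z)$ be the Euler class of $SM\to Z$. Weinstein's theorem \cite{We} states that there is a positive integer $\nu$ such that, for a suitable orientation of $Z$,
\begin{equation}\label{weinstein}
\Vol(M,g)=\frac{8\pi^2}{3}\,\nu,\qquad \int_Zx^3=2\nu .
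\end{equation}

\begin{lemma}\label{lem:volume}
If $b_2(M)=1$, then $\nu=3$.
\end{lemma}

\begin{proof}
We use integer coefficients. Since $\chi(M)=3$, the Gysin sequence of $SM\to M$ gives
\[
H^1(SM)=H^3(SM)=0,\qquad H^2(SM)=\mathbb Z\,y,\qquad H^4(SM)=\mathbb Z_3\,y^2,
\]
where $y$ is pulled back from $M$. The Gysin sequence of $SM\to Z$ then gives $H^1(Z)=H^3(Z)=0$ and $H^2(Z)=\mathbb Za\oplus\mathbb Zx$, where $a$ pulls back to $y$. It also gives the exact sequence
\begin{equation}\label{gysin}
0\longrightarrow H^2(Z)\stackrel{x}{\longrightarrow}H^4(Z)\longrightarrow\mathbb Z_3\longrightarrow0 ,
\end{equation}
in which $a^2$ has nonzero image in $\mathbb Z_3$. As $H^3(Z)=0$, the group $H^4(Z)\cong H_2(Z)$ is torsion free, and it is dual to $H^2(Z)$. Put $A=\int a^3$, $B=\int a^2x$ and $C=\int ax^2$. Taking the determinant of the first map in \eqref{gysin}, we get
\begin{equation}\label{det}
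2\nu B-C^2=\pm3 .
\end{equation}

The map $v\mapsto-v$ induces an involution $\iota$ of $Z$ with $\iota^*x=-x$. It reverses the orientation, since $x^3\ne0$. The map $v\mapsto -v$ fixes $y$, so $\iota^*a-a$ is a multiple of $x$. After adding a multiple of $x$ to $a$, we may assume that $\iota^*a=a$ or $\iota^*a=a-x$. In the first case $C=-C$, which contradicts \eqref{det} by parity. So $\iota^*a=a-x$. Applying $\iota^*$ to $ax^2$ and to $a^3$ gives
\[
C=\nu,\qquad 2A=3B-\nu .
\]
Equation \eqref{det} becomes $\nu(2B-\nu)=\pm3$, so $\nu$ is $1$ or $3$.

Suppose $\nu=1$. Then $B\in\{2,-1\}$ and $3B-1$ is even, so $B=-1$ and $A=-2$. The class $a^2-ax+x^2$ now pairs to zero with both $a$ and $x$. Thus $a^2=x(a-x)$ has zero image in $\mathbb Z_3$, a contradiction.
\end{proof}

The next lemma takes the place of a pointwise curvature bound. We regard $W^\pm$ as endomorphisms of $\Lambda^\pm$, with the Hilbert--Schmidt norm.

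\begin{lemma}\label{lem:weyl}
There is a geodesic $\gamma$ such that
\begin{equation}\label{sigma}
\sigma^2(\gamma)\le\frac32\quad\text{if }b_2=0,\qquad
\sigma^2(\gamma)\le\frac34\quad\text{if }b_2=1 .
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $v$, the maps $u\mapsto\sqrt2\,(v\wedge u)^\pm$ are isometries from $v^\perp$ onto $\Lambda^\pm$. Let $W^\pm_v$ be the endomorphisms of $v^\perp$ that correspond to $W^\pm$. Then $w_v=\frac12(W_v^++W_v^-)$, so
\[
\tr w_v^2=\frac14\left(|W^+|^2+|W^-|^2\right)+\frac12\tr(W_v^+W_v^-).
\]
Averaged over the unit sphere at a point, the last term is an $SO(4)$-invariant pairing of $W^+$ with $W^-$. These tensors lie in inequivalent irreducible representations, so the average is zero.

The scalar curvature is $12\lambda$, and the Gauss--Bonnet formula reads
\[
8\pi^2\chi(M)=\int_M\left(|W^+|^2+|W^-|^2+6\lambda^2\right)dv_g .
\]
By \eqref{weinstein}, the mean value of $\tr w_v^2$ over $SM$ is therefore
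\[
\frac{3\chi(M)}{4\nu}-\frac32\lambda^2 .
\]
The geodesic flow preserves the Liouville measure, so this is also the mean value of $\sigma^2$. Hence some geodesic has $\sigma^2\le3\chi(M)/(4\nu)$. If $b_2=0$, then $\chi=2$ and $\nu\ge1$. If $b_2=1$, then $\chi=3$ and $\nu=3$.
\end{proof}

\section{Eigenvalue comparison and the volume}\label{sec:comparison}

We now show that the eigenvalue count \eqref{count} forces $\lambda$ to be large.

\begin{theorem}\label{thm:volume}
Along every geodesic $\gamma$,
\begin{align}
6\lambda&\ge\frac{11}2-\frac{10}9\,\sigma^2(\gamma)&&\text{if }e_9\le\lambda,\label{nine}\\
6\lambda&\ge3-\frac53\,\sigma^2(\gamma)&&\text{if }e_7\le\lambda.\label{seven}
\end{align}
Consequently \eqref{lower} holds. In particular $\lambda>0$, and
\begin{equation}\label{vol}
\nu\lambda^2>\frac13\quad\text{if }b_2=0,\qquad
\nu\lambda^2>\frac14\quad\text{if }b_2=1 .
\end{equation}
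\end{theorem}

\begin{remark}
The number $\nu\lambda^2$ is the volume of the rescaled metric with $\Ric=3g$, divided by the volume of the unit sphere. It equals $1$ for the round metric and $3/4$ for the Fubini--Study metric.
\end{remark}

\begin{proof}
We compare $H$ with $-\nabla_t^2$. Complexify the normal bundle, and use the measure $dt/2\pi$ in all $L^2$ products. The holonomy around $\gamma$ is a rotation of $\mathbb R^3$ through an angle $2\pi\theta$, with $0\le\theta\le\frac12$. So there is a parallel unitary frame $n_0,n_+,n_-$ along $\gamma:\mathbb R\to M$ such that $n_0$ is real and periodic, $n_-=\overline{n_+}$, and
\[
n_\pm(t+2\pi)=e^{\mp2\pi i\theta}n_\pm(t).
\]
The periodic sections
\begin{equation}\label{basis}
e^{i\xi t}n_0\ \ (\xi\in\mathbb Z),\qquad e^{i\xi t}n_\pm\ \ (\xi\in\mathbb Z\pm\theta)
\end{equation}
form an orthonormal basis of eigensections of $-\nabla_t^2$, with eigenvalues $\xi^2$. We call the first family \emph{axial} and the other two \emph{planar}. The values of $|\xi|$ are
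\[
0,\,1,\,1,\,2,\,2,\dots\ \ \text{(axial)},\qquad
\theta,\,1-\theta,\,1+\theta,\,2-\theta,\,2+\theta,\dots\ \ \text{(planar)}.
\]

For $\varphi$ in \eqref{basis}, the numbers $\langle w\varphi,\varphi\rangle$ and $\|w\varphi\|^2$ depend only on the family of $\varphi$. The three values of $\|w\varphi\|^2$ add up to $\sigma^2$. Since $w$ is real, symmetric and trace free, there is a number $m$ with
\begin{equation}\label{m}
\langle w\varphi,\varphi\rangle=m\ \ \text{(axial)},\qquad
\langle w\varphi,\varphi\rangle=-\frac m2\ \ \text{(planar)}.
\end{equation}
This is where the Einstein condition enters the comparison.

Fix $\mu\in\mathbb R$ and write $b=\xi^2-\mu$. Assign a weight $q>0$ to each element of \eqref{basis}, in the same way for both planar families, and with $q=|b|$ for all but finitely many elements. For each family define
\[
\alpha=\sum\frac{(q-b)^2}{4q},\qquad
\beta=\sum\frac{q-b}{2q},\qquad
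\kappa=\sum\frac1{4q}.
\]
We use the subscript $0$ for the axial family and $1$ for a planar one. An element with $q=|b|$ contributes $|b|$ to $\alpha$ and $1$ to $\beta$ if $b<0$. It contributes to neither if $b>0$.

\begin{claim}\label{cl:trace}
For every $N\ge1$,
\begin{equation}\label{trace}
\sum_{j=1}^N(\mu-e_j)\le\alpha_0+2\alpha_1+(\beta_0-\beta_1)\,m+\max(\kappa_0,\kappa_1)\,\sigma^2 .
\end{equation}
\end{claim}

\begin{proof}[Proof of the Claim]
For real $s$ and $q>0$ we have $(s-q)^2+4qs=(s+q)^2\ge0$. Hence
\[
\max(-s,0)\le\frac{(s-q)^2}{4q}.
\]
Let $T=\max(\mu-H,0)$, defined by the spectral theorem. For $\varphi$ in \eqref{basis} with weight $q$, the inequality above gives
\[
\langle T\varphi,\varphi\rangle\le\frac{\|(H-\mu-q)\varphi\|^2}{4q}
=\frac{(q-b)^2}{4q}+\frac{q-b}{2q}\langle w\varphi,\varphi\rangle+\frac{\|w\varphi\|^2}{4q}.
\]
Sum over the basis and use \eqref{m}. The left side becomes $\tr T$, which is at least $\sum_{j\le N}(\mu-e_j)$.
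\end{proof}

The high frequencies in $\kappa_0$ and $\kappa_1$ are handled by one elementary estimate.

\begin{claim}\label{cl:tail}
If $\mu\le\frac52$ and $0\le\theta\le\frac12$, then
\[
\sum_{j\ge3}\left(\frac1{(j-\theta)^2-\mu}+\frac1{(j+\theta)^2-\mu}\right)\le\frac{16}{15}.
\]
\end{claim}

\begin{proof}[Proof of the Claim]
The sum increases with $\mu$, so take $\mu=\frac52$. The function $f(\xi)=1/(\xi^2-\frac52)$ is convex for $\xi\ge\frac52$, so the sum is largest at $\theta=\frac12$. There it equals
\[
f\left(\tfrac52\right)+2\sum_{j\ge3}\frac1{j^2+j-\frac94}
\le\frac4{15}+2\sum_{j\ge3}\frac1{j^2-\frac14}=\frac4{15}+\frac45 .\qedhere
\]
\end{proof}

\medskip
\noindent\emph{Proof of \eqref{nine}.}
Take $\mu=\frac52-\theta(1-\theta)$, so that $\frac94\le\mu\le\frac52$. The planar elements with $|\xi|=1+\theta$ and $|\xi|=2-\theta$ then have $b=-\delta$ and $b=\delta$, where $\delta=\frac32-3\theta$. Give these the weight $q=\frac32$, and give every other element the weight $|b|$.

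In a planar family, the two exceptional elements together contribute $1$ to $\beta_1$. Their contribution to $\alpha_1$ is
\[
\frac{(\frac32+\delta)^2+(\frac32-\delta)^2}{6}=\delta+3\theta^2=\mu-(1+\theta)^2+3\theta^2 .
\]
Since $\theta^2+(1-\theta)^2+(1+\theta)^2=2+3\theta^2$, we obtain
\[
\alpha_0=\alpha_1=3\mu-2,\qquad\beta_0=\beta_1=3 .
\]
Next, $\mu-\theta^2\ge2$, while $\mu-(1-\theta)^2$ and $(2+\theta)^2-\mu$ are at least $\frac32$. By Claim \ref{cl:tail},
\begin{align*}
4\kappa_0&\le\frac1\mu+\frac2{\mu-1}+\frac2{4-\mu}+\frac{16}{15}
\le\frac49+\frac85+\frac43+\frac{16}{15}=\frac{40}9,\\
4\kappa_1&\le\frac12+\frac23+\frac43+\frac23+\frac{16}{15}=\frac{127}{30}<\frac{40}9 .
\end{align*}
Apply \eqref{trace} with $N=9$, using $e_4,\dots,e_9\le\lambda$:
\[
9\mu-(e_1+e_2+e_3)-6\lambda\le9\mu-6+\frac{10}9\sigma^2 .
\]
The sum $e_1+e_2+e_3$ is at most the sum of $\langle H\varphi,\varphi\rangle$ over any three orthonormal sections. Choose $n_0$ and $e^{\pm i\theta t}n_\pm$. By \eqref{m} the terms containing $w$ cancel, so $e_1+e_2+e_3\le2\theta^2\le\frac12$. This proves \eqref{nine}.

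\medskip
\noindent\emph{Proof of \eqref{seven}.}
Take $\mu=\frac32$. Give the planar elements with $|\xi|=1+\theta$ the weight $q=\max(\frac12,b)$, and give every other element the weight $|b|$. For the exceptional elements, $q-b$ equals
\[
\eta=\max(0,\,1-2\theta-\theta^2)\in[0,1],
\]
and $q=\frac12$ whenever $\eta>0$. Therefore
\[
\alpha_0=\frac52,\qquad\beta_0=3,\qquad
\alpha_1=3-\theta^2-(1-\theta)^2+\frac{\eta^2}2,\qquad\beta_1=2+\eta .
\]
By Claim \ref{cl:tail},
\[
4\kappa_0\le\frac23+4+\frac45+\frac{16}{15}=\frac{98}{15},
\qquad
4\kappa_1\le F(\theta)+2+\frac{16}{15},
\]
where
\[
F(\theta)=\frac1{\frac32-\theta^2}+\frac1{\frac32-(1-\theta)^2}
+\frac1{(2-\theta)^2-\frac32}+\frac1{(2+\theta)^2-\frac32}.
\]
Each term of $F$ is convex on $[0,\frac12]$. Also $F(0)=\frac{52}{15}$ and $F(\frac12)=\frac{44}{15}+\frac4{19}<\frac{52}{15}$. So $\kappa_0$ and $\kappa_1$ are both at most $\frac{49}{30}<\frac53$.

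Apply \eqref{trace} with $N=7$, using $e_2,\dots,e_7\le\lambda$. Since $2\theta^2+2(1-\theta)^2=1+(1-2\theta)^2$, the result can be written as
\begin{equation}\label{almost}
6\lambda\ge3+(1-2\theta)^2-\eta^2-e_1-(1-\eta)m-\frac53\sigma^2 .
\end{equation}
It remains to remove $m$. Testing $H$ on $n_0$ and on $e^{i\theta t}n_+$ gives $e_1\le-m$ and $e_1\le\theta^2+\frac m2$. Combine these with coefficients $1-\frac23\eta$ and $\frac23\eta$:
\[
e_1+(1-\eta)m\le\frac23\eta\theta^2 .
\]
Finally,
\[
\eta^2+\frac23\eta\theta^2\le(1-2\theta)^2 .
\]
This is clear if $\eta=0$, and otherwise it follows from $1-2\theta=\eta+\theta^2$. Substituting the last two inequalities into \eqref{almost} proves \eqref{seven}.

\medskip
Now let $\gamma$ be the geodesic of Lemma \ref{lem:weyl}, and use Lemma \ref{lem:index}. If $b_2=0$, then \eqref{nine} gives $6\lambda\ge\frac{11}2-\frac53=\frac{23}6$. Hence
\[
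\nu\lambda^2\ge\left(\frac{23}{36}\right)^2=\frac{529}{1296}>\frac13 .
\]
If $b_2=1$, then \eqref{seven} gives $6\lambda\ge3-\frac54=\frac74$. Hence, by Lemma \ref{lem:volume},
\[
\nu\lambda^2\ge3\left(\frac7{24}\right)^2=\frac{49}{192}>\frac14 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{Main} and Corollary \ref{Cor}}\label{sec:rigidity}

We use two known results about a closed oriented Einstein four-manifold with scalar curvature $S>0$. The first is the gap theorem of Gursky and LeBrun \cite[Theorem 1]{GL} (see also \cite{Gu}): if $W^+\not\equiv0$, then
\begin{equation}\label{gap}
\int_M|W^+|^2\,dv_g\ge\int_M\frac{S^2}{24}\,dv_g .
\end{equation}
The same holds for $W^-$. The second is Hitchin's theorem \cite{Hi}: if $W^+\equiv0$ or $W^-\equiv0$, then the manifold is homothetic to the round $S^4$ or to the Fubini--Study $\mathbb{CP}^2$.

\begin{proof}[Proof of Theorem \ref{Main}]
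Assume first that $M$ is simply connected, and normalize $g$ by \eqref{normal}. Theorem \ref{thm:volume} gives $S=12\lambda>0$. Suppose that neither $W^+$ nor $W^-$ vanishes identically. The Gauss--Bonnet and signature formulas, together with \eqref{gap} and \eqref{weinstein}, give for both signs
\[
2\chi(M)\pm3\tau(M)=\frac1{4\pi^2}\int_M\left(2|W^\pm|^2+6\lambda^2\right)dv_g
\ge\frac{18\lambda^2}{4\pi^2}\cdot\frac{8\pi^2\nu}3=12\,\nu\lambda^2 .
\]
By Lemma \ref{lem:index} there are two cases. If $b_2=0$, then $2\chi-3|\tau|=4$, so $\nu\lambda^2\le\frac13$. If $b_2=1$, then $2\chi-3|\tau|=3$, so $\nu\lambda^2\le\frac14$. Each conclusion contradicts \eqref{vol}. Thus $W^+$ or $W^-$ vanishes, and Hitchin's theorem applies.

For general $M$, let $L$ be the least period. The geodesic loops of length $L$ at a point $p$ are parametrized by a connected sphere, so they all represent one element of $\pi_1(M,p)$. Reversing a loop shows that this element has order $d\le2$, and $d$ does not depend on $p$. Every geodesic of the universal cover therefore has least period $dL$. The cover has finite diameter, so it is a closed Zoll manifold, and it is $S^4$ or $\mathbb{CP}^2$ by the first part.

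The order of $\pi_1(M)$ divides the Euler characteristic of the cover. On $S^4$, the only isometric involution without fixed points is the antipodal map. On $\mathbb{CP}^2$, a map of order three has Lefschetz number $3$ and so has a fixed point. Hence the only nontrivial quotient is the round $\mathbb{RP}^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Einstein metrics are real-analytic in suitable coordinates \cite{DK}, so the geodesic flow $\phi_t$ is real-analytic. The set
\[
\{(v,T)\in SM\times(0,\infty):\phi_T(v)=v\}
\]
is analytic, hence a countable union of submanifolds. Suppose that its projection to $SM$ has positive measure. By Sard's theorem, the projection is a submersion at some point of one of these submanifolds. So there are a connected open set $U\subset SM$ and a smooth function $T>0$ on $U$ with $\phi_{T(v)}(v)=v$.

Differentiate this identity and apply the contact form, which is preserved by the flow and equals $1$ on its generator. This gives $dT=0$. Thus $\phi_T$ is the identity on $U$ for a constant $T$, and by analyticity it is the identity on $SM$. All geodesics of $g$ are therefore closed.

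Radeschi and Wilking \cite{RW} proved that a metric on $S^n$, $n\ge4$, with all geodesics closed is Zoll. By Theorem \ref{Main}, $g$ is round, contrary to our assumption. Hence the periodic vectors form a set of measure zero. Under this condition, \eqref{weyl} is the theorem of Duistermaat and Guillemin \cite{DG}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Besse} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Cheng} L. Cheng, \emph{On positively curved Einstein four-manifolds with Euler characteristic at most three}, arXiv:2609.23337.

\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer, \emph{A positive density analogue of the Lieb--Thirring inequality}, Duke Math. J. 162 (2013).

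\bibitem{Green} L. W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math. 78 (1963).

\bibitem{Gu} M. J. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000).

\bibitem{GL} M. J. Gursky and C. LeBrun, \emph{On Einstein manifolds of positive sectional curvature}, Ann. Global Anal. Geom. 17 (1999).

\bibitem{GM1} M. J. Gursky and A. Malchiodi, \emph{Mass and volume of four-dimensional Einstein metrics}, arXiv:2512.07257.

\bibitem{GM2} M. J. Gursky and A. Malchiodi, \emph{Einstein four-manifolds of positive sectional curvature and ADM mass}, arXiv:2609.30803.

\bibitem{Hi} N. Hitchin, \emph{K\"ahlerian twistor spaces}, Proc. London Math. Soc. 43 (1981).

\bibitem{LS} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{LinS} S. Lin and B. Schmidt, \emph{Real projective spaces with all geodesics closed}, Geom. Funct. Anal. 27 (2017).

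\bibitem{OA1} OpenAI, \emph{Positively curved Einstein four-manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Zero-plane rigidity for Einstein four-manifolds}, preprint, October 2026, github.com/openai/math.

\bibitem{RW} M. Radeschi and B. Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. 210 (2017).

\bibitem{Re} A. G. Reznikov, \emph{The weak Blaschke conjecture for $\mathbb{CP}^n$}, Proc. Amer. Math. Soc. 117 (1993).

\bibitem{Ts} C. Tsukamoto, \emph{Infinitesimal Blaschke conjectures on projective spaces}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{We} A. Weinstein, \emph{On the volume of manifolds all of whose geodesics are closed}, J. Differential Geom. 9 (1974).

\bibitem{Ya} C. T. Yang, \emph{Any Blaschke manifold of the homotopy type of $\mathbb{CP}^n$ has the right volume}, Pacific J. Math. 151 (1991).

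\end{thebibliography}

\end{document}
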